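\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
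\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}

\title[The Calder\'on problem for Beltrami fields]{The Calder\'on problem for Beltrami fields on smooth manifolds with local data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Cauchy data of the Beltrami equation $\curl u=\lambda u$, at one frequency and on an arbitrarily small open part of the boundary, determine a smooth compact oriented Riemannian three-manifold up to isometry. Uniqueness was previously known for simply connected real analytic manifolds with data on the whole boundary. For real analytic manifolds we also show that a finite-dimensional part of the data can be discarded. The proof combines a Poisson embedding taken up to linear isomorphisms with a rigidity estimate for differential operators that approximately preserve Beltrami fields.
\end{abstract}
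\maketitle

\section{Introduction}

Beltrami fields are the eigenfields of the curl operator. They describe force-free magnetic fields and a basic class of steady Euler flows. Enciso and Valero~\cite{EV} posed the problem of recovering a Riemannian three-manifold from the boundary values of these fields. We prove uniqueness for smooth metrics, without topological assumptions and with measurements on any open part of the boundary.

\subsection{The boundary value problem}
Let $(M,g)$ be a smooth compact connected oriented Riemannian three-manifold with nonempty boundary, and fix $\lambda\in\R\setminus\{0\}$. A \emph{Beltrami field} is a real one-form satisfying
\[
 \curl u=\lambda u,\qquad \curl=*d.
\]
Let $\nu$ be the outward unit normal, $\iota:\p M\to M$ the inclusion, and $dS$ the oriented area form. A Beltrami field satisfies
\begin{equation}\label{eq:flux}
 d(\iota^*u)=\lambda\,u(\nu)\,dS.
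\end{equation}
For a nonempty connected open set $\Gamma\subset\p M$, the local Cauchy data are
\[
 \cC^\Gamma=\bigl\{(u(\nu)|_\Gamma,\ \iota^*u|_\Gamma):
 u\in\Omega^1(M),\ \curl u=\lambda u,\ u(\nu)\in C_c^\infty(\Gamma)\bigr\}.
\]
Thus the fields are tangent to the inaccessible part of the boundary.

As in \cite{EV}, we always assume that $\lambda$ is \emph{nonsingular}: it is not an eigenvalue of the self-adjoint curl operator of Yoshida and Giga~\cite{YG}, and $\lambda^2$ is not a Dirichlet eigenvalue of the Hodge Laplacian. This excludes a discrete set. Each $f\in C_c^\infty(\Gamma)$ of mean zero is then the normal component of exactly one Beltrami field $u_f$ that is $L^2$-orthogonal to the harmonic fields tangent to $\p M$; see \cite[Section~1.2]{EV}. The local \emph{normal-to-tangential map} is
\[
 \Sigma^\Gamma f=\iota^*u_f|_\Gamma .
\]
Its graph has codimension at most the first Betti number $b_1(M)$ in $\cC^\Gamma$.

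\subsection{The gauge and the main results}
An orientation preserving isometry that fixes $\Gamma$ pointwise does not change these data. We show that there is no other ambiguity. In the following statements, $(M_1,g_1)$ and $(M_2,g_2)$ are manifolds as above, $\lambda$ is nonsingular for both, and $\Gamma$ is identified with an open subset of each boundary.

\begin{thm}\label{thm:main}
If $\cC_1^\Gamma\subset\cC_2^\Gamma$, then there is an orientation preserving diffeomorphism $\Phi:M_1\to M_2$, smooth up to the boundary, such that
\begin{equation}\label{eq:conclusion}
 \Phi^*g_2=g_1,\qquad \Phi|_\Gamma=\Id .
\end{equation}
\end{thm}

\begin{cor}\label{cor:NT}
If $\Sigma_1^\Gamma=\Sigma_2^\Gamma$ and $b_1(M_1)=0$, the conclusion of Theorem~\ref{thm:main} holds.
\end{cor}

For analytic manifolds, the normal-to-tangential map suffices in every topology, and it is needed only modulo operators of finite rank.

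\begin{thm}\label{thm:analytic}
Suppose that the manifolds, their metrics, and the identification of $\Gamma$ are real analytic up to the boundary. If
\begin{equation}\label{eq:H}
 \Sigma_1^\Gamma f=\Sigma_2^\Gamma f
 \quad\text{for all $f$ in a subspace $\mathcal F\subset C_c^\infty(\Gamma)$ of finite codimension},
\end{equation}
the conclusion of Theorem~\ref{thm:main} holds.
\end{thm}

One case is not covered. If the metrics are only smooth and both Betti numbers are positive, we use all of $\cC^\Gamma$, that is, $\Sigma^\Gamma$ together with the traces of the finite-dimensional space of Beltrami fields tangent to $\p M$. We do not prove that $\Sigma^\Gamma$ alone suffices there.

\subsection{Relation to earlier work}
Sylvester and Uhlmann~\cite{SU} solved Calder\'on's problem~\cite{Cal} for smooth isotropic conductivities in dimensions at least three. Real analytic metrics were recovered by Lee and Uhlmann~\cite{LeeU} and by Lassas and Uhlmann~\cite{LU}. Under analyticity assumptions there are corresponding results for differential forms~\cite{KLU}, Maxwell's equations~\cite{Liu}, and harmonic spinors~\cite{Val}. V\"ansk\"a~\cite{Van} studied obstacle scattering for Euclidean Beltrami fields.

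The closest result is due to Enciso and Valero~\cite{EV}. They proved boundary determination for the normal-to-tangential map, which we use, and uniqueness for simply connected real analytic manifolds from full data. They point out simple connectivity and full data as restrictions of their method. Theorem~\ref{thm:analytic} removes both, and Corollary~\ref{cor:NT} removes analyticity and full data.

Smooth uniqueness for the scalar Laplacian is the subject of the preprint \cite{OAa}, and \cite{OAb} treats connection Laplacians. C\^arstea, Feizmohammadi, Krupchyk, and Uhlmann~\cite{CFKU} simplified the argument and extended it to magnetic Schr\"odinger operators. From \cite{OAa} we take the scheme of continuing a mixed kernel from a cross, using its flux through small spheres to transfer solutions, and applying a local theorem at the point where a ball touches the unknown region. The weighted estimate based on convexity of a conformally changed distance is the method of \cite{CFKU}. We prove the versions needed here in the appendices.

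The theorems in those papers do not apply to our data. A Beltrami field solves a Helmholtz system, but its boundary data contain one free function, whereas the Dirichlet problem for that system contains three. The fundamental kernel has order zero, and there are no constant or coordinate solutions with which to cancel the first moments of a transfer operator. Our substitute is Proposition~\ref{prop:rigid}, which controls the moments up to any prescribed order. As a result, a polynomial bound for the kernel near the diagonal is enough.

The Poisson embedding was introduced by Lassas, Liimatainen, and Salo~\cite{LLS}. C\^arstea, Liimatainen, Lin, and Trad~\cite{CLLT} compare such embeddings up to a scalar factor, using the quotient coordinates of \cite{LLSc}. We use vector-valued versions of their separation and continuation arguments. The factor becomes a linear isomorphism, and the denominator of the coordinates becomes a coframe.

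\subsection{Outline of the proof}
We attach a common cap along $\Gamma$ and construct symmetric fundamental kernels for $\curl-\lambda$ that agree on it. Symmetry is available because we allow sources with nonzero divergence. Fields generated in the cap separate points, even up to linear isomorphisms. It therefore suffices to extend a partial isometry across one point of a smooth surface.

Near that point, a mixed kernel defines an operator $T$ taking $g_1$-Beltrami fields to $g_2$-Beltrami fields. If $Tu(y)$ is controlled by the values of $u$ within distance $\rho$ of $y$, then $T-\Id$ is close to a differential operator of high order. The Beltrami equations force its coefficients, and also $g_2-g_1$, to be bounded by a high power of $\rho$. This permits continuation of the kernel closer to the diagonal. Iteration gives $g_1=g_2$ near the point.

\medskip\noindent\textbf{Organization of the paper.}
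Section~\ref{sec:boundary} constructs the cap and the kernels, and Section~\ref{sec:poisson} treats the Poisson embedding and jets. Section~\ref{sec:rigid} proves the rigidity estimate. Local and global continuation occupy Sections~\ref{sec:local} and~\ref{sec:global}. The appendices contain the two analytic tools for mixed kernels.

\section{Boundary determination}\label{sec:boundary}

A Beltrami field satisfies $\delta u=0$ and $Lu=0$, where
\[
 L=d\delta+\delta d-\lambda^2=\curl^2+d\delta-\lambda^2 .
\]
This system has scalar principal part, so it has unique continuation from open sets~\cite{Aro}. A Beltrami field with $\iota^*u=0$ on an open boundary set also vanishes, because its extension by zero across that set is a weak solution.

The graph of $\Sigma_j^\Gamma$ has finite codimension in $\cC_j^\Gamma$. Hence \eqref{eq:H} holds if and only if $\cC_1^\Gamma\cap\cC_2^\Gamma$ has finite codimension in $\cC_1^\Gamma$. In particular, it holds under the hypotheses of either theorem. We assume it from now on.

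\subsection{A common cap}
We use the following result \cite[Theorem~A and Section~2]{EV}: for nonsingular $\lambda$, the normal-to-tangential map is a pseudodifferential operator of order zero, and its full symbol in an oriented boundary chart determines the Taylor series of the metric in the associated boundary normal coordinates.

By \eqref{eq:flux} and \eqref{eq:H}, the oriented area forms agree on $\Gamma$. By \eqref{eq:H}, the two pseudodifferential operators differ on $\Gamma$ by an operator with finite-dimensional smooth range, which is smoothing. Thus $g_1$ and $g_2$ have the same Taylor series along $\Gamma$ in boundary normal coordinates $(x',t)$, $t\ge0$.

Choose a disc $D\Subset\Gamma$ and a small smooth function $b\geq0$ with $\{b>0\}=D$. Enlarge $M_j$ to a smooth manifold $\wt M_j$ by moving the boundary to $t=-b(x')$. Both metrics extend smoothly, with a common value on the cap $E=\{-b(x')<t<0\}$. In the analytic case we use the analytic extension, so that the interior of $\wt M_j$ is analytic. Fix a closed ball $Q\subset E$ and an open ball $O_0\Subset E\setminus Q$, and put
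\[
 O=E\setminus Q,\qquad \cN_j=\operatorname{int}\wt M_j\setminus Q .
\]
These sets are connected.

\subsection{Fundamental kernels}
\begin{definition}
A \emph{fundamental kernel} on an open oriented three-manifold is the Schwartz kernel $G(x,y)\in T_x^*\otimes T_y^*$ of a formally symmetric operator $G$ such that $(\curl-\lambda)GJ=J$ for all smooth compactly supported one-forms $J$.
\end{definition}

\begin{lem}\label{lem:kernel}
A fundamental kernel is smooth off the diagonal, and locally
\begin{equation}\label{eq:Gbound}
 |\p^\alpha G(x,y)|\le C_\alpha|x-y|^{-3-|\alpha|}.
\end{equation}
If $V$ is a relatively compact smooth domain, $u$ is a Beltrami field near $\overline V$, and $x,y\in V$, then
\begin{equation}\label{eq:reproduce}
 \int_{\p V}G(\cdot,y)\wedge u=u(y),\qquad
 \int_{\p V}G(\cdot,y)\wedge G(\cdot,x)=0 .
\end{equation}
\end{lem}
\begin{proof}
Since $\delta GJ=-\lambda^{-1}\delta J$, we have $LG=R$, where $R=\curl+\lambda-\lambda^{-1}d\delta$. Symmetry gives $GL=R$. Let $L'$ be a local parametrix of $L$. As $L$ and $R$ commute, the elliptic operator $L_x+L_y$ maps the kernel of $G-L'R$ to a smooth kernel. Thus $G$ is a pseudodifferential operator of order zero, which gives \eqref{eq:Gbound}. Both identities in \eqref{eq:reproduce} follow from Stokes' theorem and
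\[
 d(w\wedge u)=\bigl(\pair{(\curl-\lambda)w}{u}-\pair{w}{(\curl-\lambda)u}\bigr)\,dV .
\]
In the second identity the contributions of the two poles cancel by symmetry; the case $x=y$ follows by continuity.
\end{proof}

\begin{prop}\label{prop:green}
There are fundamental kernels $G_j$ on $\cN_j$ and a subspace $\cD\subset\Omega_c^1(O_0)$ of finite codimension with the following properties. For $J\in\Omega_c^1(O_0)$, the form $G_jJ$ extends smoothly to $\wt M_j$ with zero normal component. For $J\in\cD$, we have $G_1J=G_2J$ on $O$. If $\cC_1^\Gamma\subset\cC_2^\Gamma$, we can take $\cD=\Omega_c^1(O_0)$.
\end{prop}
\begin{proof}
We first work on one of the manifolds. Let $\mathcal V$ be the orthogonal complement of the closed forms in $L^2$, and $\Pi$ the orthogonal projection onto $\mathcal V$. By the Hodge--Morrey--Friedrichs decomposition \cite[Chapter~2]{Sch}, $\Pi$ preserves Sobolev regularity, smooth elements of $\mathcal V$ have zero normal component, and each $v\in\mathcal V$ equals $\curl a$ for a form $a$ with $\iota^*a=0$ and $\norm a_{H^{s+1}}\le C_s\norm v_{H^s}$. Put $Sv=\Pi a$. Then $\curl Sv=v$, and $S$ is compact on $\mathcal V$. It is self-adjoint by integration by parts.

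The kernel of $\Id-\lambda S$ has a finite basis of smooth Beltrami fields $n_k$. By unique continuation there are smooth forms $a_k$ supported in the interior of $Q$ with $\pair{a_k}{n_l}=\delta_{kl}$. Set $\Pi_0J=J-\sum_k\pair J{n_k}a_k$ and
\[
 G=\Pi_0^*\bigl((\Id-\lambda S)^{-1}S\Pi-\lambda^{-1}(\Id-\Pi)\bigr)\Pi_0,
\]
where the inverse is taken to be zero on the span of the $n_k$. This operator is symmetric, $GJ$ has zero normal component, and $(\curl-\lambda)GJ=\Pi_0J$. Since $\Pi_0J=J$ outside $Q$, we obtain a fundamental kernel on $\cN$.

Now let $J\in\Omega^1_c(O)$. The restriction of $G_1J$ to $M_1$ has Cauchy data in $\cC_1^\Gamma$. For $J$ in a subspace of finite codimension, these are also the data of a unique Beltrami field on $M_2$. Glue this field to $G_1J|_E$ and subtract $G_2J$. The result is a Lipschitz form $w$ on $\wt M_2$ with zero normal component, and $(\curl-\lambda)w$ lies in the span of the forms $a_k$ chosen for the two manifolds. The div--curl system with prescribed normal component is elliptic, so all such $w$ form a finite-dimensional space $\mathcal W$ of smooth forms. As $w$ depends linearly on $J$, it vanishes on a subspace of finite codimension.

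If $\cC_1^\Gamma\subset\cC_2^\Gamma$, the gluing is possible for every $J$. On $O$, the operator $G_1-G_2$ is then symmetric with range in $\mathcal W|_O$. Its kernel has the form $\sum c_{kl}w_k\otimes w_l$, with $w_k\in\mathcal W$ and $c_{kl}=c_{lk}$. Adding this sum to $G_2$ proves the last assertion.
\end{proof}

\section{Poisson embedding}\label{sec:poisson}

\subsection{Jets of Beltrami fields}\label{ssec:jets}
Write $B_r=B(0,r)\subset\R^3$. Consider metrics $g=g^\eps$ converging to the Euclidean metric in $C^\infty(\overline B_5)$ and nonzero frequencies $\lambda=\lambda^\eps\to0$ as $\eps\to0$. Dilation about any interior point produces such a family.

Let $S_0^m$ be the bundle of trace-free symmetric $m$-tensors, and let $[u]_m\in S_0^{m+1}$ be the trace-free symmetric part of $\nabla^mu$. Fix a homogeneous basis $q_1,q_2,\dots$ of the harmonic polynomials vanishing at the origin, with
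\[
 q_1=x_1,\quad q_2=x_2,\quad q_3=x_3,\quad q_4=\tfrac12(x_1^2+x_2^2)-x_3^2 .
\]

\begin{lem}\label{lem:jets}
There are Beltrami fields $u_i$ on $B_5$ converging to $dq_i$ in $C^\infty(\overline B_5)$. For fixed $N$ and small $\eps$, the following hold at every $y\in\overline B_4$.
\begin{enumerate}
\item The $N$-jets of the $u_i$ with $\deg q_i\le N+1$ are a basis of the space of $N$-jets of local Beltrami fields.
\item The map $j^N_yu\mapsto([u]_0,\dots,[u]_N)$ is an isomorphism from this space onto $\bigoplus_{m\le N}S_0^{m+1}$.
\item For $m\leq N$, the tensor $\nabla^mu-[u]_m$ is a linear function of $[u]_0,\dots,[u]_{m-1}$.
\end{enumerate}
All these linear maps, and the inverses in \textup{(1)} and \textup{(2)}, remain bounded in $C^\infty$ as $\eps\to0$.
\end{lem}
\begin{proof}
Choose a one-form $w_i^0$ with harmonic polynomial coefficients and Euclidean divergence $q_i$. Solve $Lw_i=0$ in $B_5$ with boundary value $w_i^0$. For small $\eps$ this is possible, and $w_i\to w_i^0$ smoothly. Put $u_i=\curl(\curl+\lambda)w_i$. Then $(\curl-\lambda)u_i=\curl Lw_i=0$, and $u_i\to dq_i$.

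If the $(m-1)$-jet of a Beltrami field vanishes at $y$, the equations $du=\lambda*u$ and $\delta u=0$ show that $\nabla^mu(y)$ is symmetric and trace-free. This proves injectivity in (2), and also (3). In the Euclidean limit the images of the $dq_i$ with $\deg q_i\le N+1$ form a basis of $\bigoplus_{m\le N}S_0^{m+1}$ at every point. The same holds for the $u_i$ when $\eps$ is small, and the remaining assertions follow.
\end{proof}

In particular, on any manifold a local Beltrami field can have any value at a given interior point.

\subsection{\texorpdfstring{$Z$}{Z}-coordinates}
The fields $u_1,u_2,u_3$ form a coframe. Dividing $u_4$ by it gives functions $Z^a$ with
\begin{equation}\label{eq:Z}
 u_4=Z^1u_1+Z^2u_2+Z^3u_3 .
\end{equation}
Since $Z\to(x_1,x_2,-2x_3)$ smoothly, these functions are coordinates for small $\eps$. They do not change if the four fields are multiplied by the same invertible matrix function.

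\subsection{Separation up to linear isomorphisms}
For $x\in\wt M_j$, define
\[
 P_j(x):\cD\to T_x^*\wt M_j,\qquad P_j(x)J=(G_jJ)(x).
\]
We say that $x\in\wt M_1$ and $y\in\wt M_2$ are \emph{matched} by a linear isomorphism $\Theta:T_x\wt M_1\to T_y\wt M_2$ if $P_1(x)=\Theta^*P_2(y)$. Each point of $O$ is matched with itself by the identity.

\begin{prop}\label{prop:separation}
There are finite sets $F_j\subset\cN_j$, empty if $\cD=\Omega_c^1(O_0)$, with the following property. A point $x\in\cN_1\setminus F_1$ has at most one match $(y,\Theta)$ with $y\in\cN_2\cup\p\wt M_2$, and for such a match $y\in\cN_2\setminus F_2$. The same holds with the indices interchanged.
\end{prop}
\begin{proof}
Suppose that $\sum_i\pair{G_jJ(x_i)}{e_i}=0$ for all $J\in\Omega_c^1(O_0)$, where the $x_i\in\cN_j$ are finitely many distinct points. By symmetry, the distribution $w=G_j(\sum e_i\delta_{x_i})$ vanishes on $O_0$. By unique continuation it is supported in $\{x_i\}$. If $u$ is a Beltrami field near these points, then
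\[
 \sum_i\pair{u(x_i)}{e_i}=\pair{(\curl-\lambda)w}{u}=0 .
\]
The values $u(x_i)$ are arbitrary, so every $e_i$ is zero.

Consequently the sums $\sum e_i\delta_{x_i}$ that annihilate $G_j\cD$ form a space of dimension at most $\operatorname{codim}\cD$. Let $F_j^0$ be the finite union of their supports. If $x\in\cN_j\setminus F_j^0$, then $P_j(x)$ is surjective, and a relation $P_j(x)=\Theta^*P_j(x')$ with $x'\in\cN_j$ forces $x'=x$ and $\Theta=\Id$.

Let $F_1$ consist of $F_1^0$ and the points of $\cN_1$ matched with a point of $F_2^0$, and define $F_2$ symmetrically. These sets are finite by the preceding paragraph. Let $x\in\cN_1\setminus F_1$ be matched with $y$. Then $P_2(y)$ is surjective, so $y\notin\p\wt M_2$, where all the fields are tangent. Also $y\notin F_2^0$, which gives uniqueness of $(y,\Theta)$. Finally, $x$ is the only point of $\cN_1$ matched with $y$, so $y\notin F_2$.
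\end{proof}

\section{Recovery of the metric from paired fields}\label{sec:rigid}

Let $g_1=g_1^\eps$, $\lambda$, $u_i$ and $Z$ be as in Section~\ref{ssec:jets} and \eqref{eq:Z}. Let $g_2=g_2^\eps$ converge to the Euclidean metric in $C^\infty(\overline B_2)$, and let $v_i$ be $g_2$-Beltrami fields on $\overline B_2$. Assume that
\begin{equation}\label{eq:paired}
 \begin{gathered}
 g_2=g_1\ \text{ and }\ v_i=u_i\quad\text{on }B_1,\\
 v_i-u_i\to0\ \text{ in }C^\infty(\overline B_2),\qquad
 v_4=Z^1v_1+Z^2v_2+Z^3v_3 .
 \end{gathered}
\end{equation}
Fix $N\ge2$. By Lemma~\ref{lem:jets} there is a unique operator
\[
 Au=\sum_{m=0}^NA_m[u]_m,\qquad A_m\in C^\infty\bigl(\overline B_2;\operatorname{Hom}(S_0^{m+1},T^*)\bigr),
\]
such that $Au_i=v_i-u_i$ whenever $\deg q_i\le N+1$. Its coefficients vanish on $B_1$ and tend to zero in $C^\infty$. We measure its error on the next two degrees by
\[
 e(r)=\max_{\deg q_i\le N+3}\ \sup_{B_r}|v_i-u_i-Au_i| .
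\]

\begin{prop}\label{prop:rigid}
There is $C$, depending only on $N$, such that for small $\eps$ and all $1\le r\le2$,
\[
 \sum_{m=0}^N\norm{A_m}_{C^0(B_r)}+\norm{g_2-g_1}_{C^4(B_r)}\le C\,e(r)^{1/2}.
\]
\end{prop}
\begin{proof}
Put $h=g_2-g_1$ and $a=\sum_m\norm{A_m}_{C^0(B_r)}+\norm h_{C^0(B_r)}$. Write $f\approx0$, and call $f$ negligible, if
\[
 \norm f_{C^k(B_r)}\le C_k\bigl(e(r)^{1/2}+a^{3/2}\bigr)
\]
for each fixed $k$, uniformly in $r$ and small $\eps$. Only finitely many $k$ will be needed. All our objects have bounded derivatives of every order. Interpolation therefore gives $v_i\approx u_i+Au_i$ for $\deg q_i\le N+3$, and bounds the $C^k(B_r)$ norms of $A_m$ and $h$ by $C_ka^{3/4}$. In particular, terms quadratic in $(A,h)$ and their derivatives are negligible.

Below, $u$ runs through the $u_i$ with $\deg q_i\le N+3$, and $v$ is the corresponding $v_i$. If a linear expression in $[u]_0,\dots,[u]_{N+2}$ is negligible for all these $u$, then each of its coefficients is negligible, by Lemma~\ref{lem:jets}. Connections, traces and inner products refer to $g_1$.

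\emph{Step 1: the coefficients of order at least two.} From $L_2v=0$ and $L_1u=0$ we get
\begin{equation}\label{eq:linearized}
 L_1(Au)+(L_2-L_1)u\approx0 .
\end{equation}
Let $m\ge2$, and suppose that $A_l\approx0$ for $l>m$. Discard these coefficients. We have $L_1=\nabla^*\nabla+\operatorname{Ric}-\lambda^2$. Commuting derivatives and using $L_1u=0$ shows that $\nabla^*\nabla[u]_l$ depends only on the $l$-jet of $u$. Also, $L_2-L_1$ has order $2<m+1$. Hence the only term of \eqref{eq:linearized} containing $[u]_{m+1}$ is $-2(\nabla^iA_m)\nabla_i[u]_m$. Regard $A_m$ as a section of $T^*\otimes S_0^{m+1}$. We obtain
\[
 \mathcal KA_m\approx0,
\]
where $\mathcal K$ is the covariant derivative followed by projection onto $T^*\otimes S_0^{m+2}$.

This conformal Killing operator has finite type (compare \cite{DS}); we recall the reason. Complex trace-free symmetric tensors can be identified with homogeneous elements of the integral domain $\C[\xi_1,\xi_2,\xi_3]/(\xi\cdot\xi)$. The Euclidean symbol of $\mathcal K$ at $\eta\in\C^3\setminus\{0\}$ is multiplication by $\eta\cdot\xi$, so it is injective. Apply the Nullstellensatz to its maximal minors. For some $k$, every derivative of order $k$ of a section $s$ is then a constant linear combination of derivatives of order $k-1$ of $\mathcal Ks$. This injectivity on $k$-th derivatives persists for nearby metrics. Thus $\p^kA_m$ is a linear combination, with smooth bounded coefficients, of derivatives of order less than $k$ of $A_m$ and $\mathcal KA_m$. Since $A_m=0$ on $B_1$, Gronwall's inequality along rays gives $A_m\approx0$. By downward induction, this holds for all $m\geq2$.

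\emph{Step 2: the coefficient of order one.} We now use the first order equation
\begin{equation}\label{eq:first}
 d(u+Au)-\lambda*_2(u+Au)\approx0 .
\end{equation}
We need an algebraic fact: if $\pi:\C^3\to\C^3$ is a homogeneous polynomial of degree $l\geq1$ and $\xi\wedge\pi(\xi)=0$ on the cone $\xi\cdot\xi=0$, then $\pi(\xi)=s(\xi)\xi$ on the cone for a polynomial $s$ of degree $l-1$. To see this, parametrize the cone by $\xi=(z^2-w^2,i(z^2+w^2),2zw)$. The ratio $s$ is holomorphic on $\C^2\setminus\{0\}$ and homogeneous of degree $2l-2$. It is therefore a polynomial in $z^2,zw,w^2$.

The tensors $\xi^{\otimes m}$ with $\xi$ null span $S_0^m\otimes\C$. The coefficient of $[u]_2$ in \eqref{eq:first}, evaluated at $\xi^{\otimes3}$, is $\xi\wedge A_1(\xi\otimes\xi)$. In an orthonormal frame this is a fixed linear function of $A_1$. By the algebraic fact, its kernel consists of the contractions with vectors. Projecting $A_1$ onto this kernel gives a vector field $Y$ and an endomorphism field $B$ with
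\[
 Au\approx\nabla_Yu+Bu .
\]
By \eqref{eq:Z} and \eqref{eq:paired}, $Au_4-\sum Z^aAu_a=0$. Hence $\sum(YZ^a)u_a\approx0$. As the $u_a$ form a coframe and $Z$ is a chart, $Y\approx0$. Thus $A_1\approx0$.

\emph{Step 3: the coefficient of order zero.} The coefficient of $[u]_1$ in \eqref{eq:first} is now $\xi\wedge A_0\xi$. The algebraic fact gives $A_0\approx\mu\Id$, where $\mu=\frac13\tr A_0$. Equation \eqref{eq:first} becomes
\[
 d\mu\wedge u-\lambda(*_2-*_1)u\approx0 .
\]
Take the wedge product with a second field $u'$. The first term is antisymmetric in $(u,u')$ and the second is symmetric. Therefore $d\mu\approx0$. Since $\mu=0$ on $B_1$, we get $A_0\approx0$.

\emph{Step 4: the metric.} We have shown that $v\approx u$. Write $*_2=*_1(\Id+\sigma)$ on one-forms; the endomorphism $\sigma$ is symmetric. The equations $d*_2v=0=d*_1u$ give
\[
 \divg(\sigma u)=\pair\sigma{[u]_1}+\pair{\divg\sigma}u\approx0 .
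\]
Thus the trace-free part of $\sigma$ and $\divg\sigma$ are negligible. It follows that $d\tr\sigma\approx0$, and so $\sigma\approx0$. In dimension three, $g$ is a smooth function of the matrix $(\det g)^{1/2}g^{-1}$ of its Hodge star. Hence $h\approx0$.

In particular, $a\le C(e(r)^{1/2}+a^{3/2})$. Since $a\to0$ with $\eps$, the last term can be absorbed. Substituting the resulting bound in $h\approx0$ completes the proof.
\end{proof}

\section{Local continuation}\label{sec:local}

\begin{thm}\label{thm:local}
Let $g_1,g_2$ be smooth metrics near $p\in\R^3$, with fundamental kernels $G_1,G_2$ for the same $\lambda\neq0$. Suppose that $g_1=g_2$ on one side $V_-$ of a smooth surface through $p$, and that $G_1=G_2$ off the diagonal of $V_-\times V_-$. Then there is an orientation preserving embedding $\Xi$ of a connected neighborhood $V$ of $p$ such that $\Xi^*g_2=g_1$, and $\Xi=\Id$ on a nonempty open subset of $V\cap V_-$.
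\end{thm}

Choose oriented coordinates with $p=(0,0,1)$, $g_j(p)$ Euclidean, and $V_-=\{x_3<1\}$ near $p$. Pull everything back by $x\mapsto p+\eps(x-p)$ and multiply the metrics by $\eps^{-2}$. We keep the same notation. The new frequency is $\eps$ times the old one, and the metrics converge smoothly to the Euclidean metric on bounded sets. The components of the pulled back double forms $G_j$ acquire a factor $\eps^2$. By \eqref{eq:Gbound}, the kernels $k_j=\lambda G_j$ therefore satisfy
\begin{equation}\label{eq:kbound}
 |\p^\alpha k_j(x,y)|\le C_\alpha|x-y|^{-3-|\alpha|}
\end{equation}
uniformly for small $\eps$. Note that $B_1\subset V_-$.

A \emph{mixed kernel} is a smooth double form on an open subset of $\R^3\times\R^3$ that is $g_1$-Beltrami in $x$ and $g_2$-Beltrami in $y$. It is annihilated by $L_{1,x}+L_{2,y}$, and hence has unique continuation. The hypotheses define a mixed kernel
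\[
 K(x,y)=\begin{cases}k_1(x,y),&y_3<1,\\ k_2(x,y),&x_3<1,\end{cases}\qquad x\ne y .
\]
We denote its extensions by $K$ as well, and put $H=K-k_1$. Then
\begin{equation}\label{eq:Heq}
 L_{1,x}H=0,\qquad L_{2,y}H=(L_1-L_2)_yk_1,\qquad H=0\ \text{ for }y\in B_1 .
\end{equation}

\subsection{Extension to a fixed distance from the diagonal}
\begin{lem}\label{lem:initial}
Let $0<\theta<1$. For small $\eps$, the kernel $K$ extends to $\{(x,y)\in B_5\times B_3:|x-y|>\theta\}$, and $H\to0$ there in $C^\infty_{\mathrm{loc}}$.
\end{lem}
\begin{proof}
All extensions below take place in a bounded region, which is fixed before $\eps$ is chosen.

Let $y^0$ have height $t=y_3^0\ge1$, and put $c=(y_1^0,y_2^0,-t)$. For large $m$ and $R$, let $Y_0,Y',Y$ be the balls about $c$ with radii $t,3t,mt$, and set
\begin{gather*}
 X=\{2mt<|x-c|<2R\},\qquad X'=\{3mt<|x-c|<R\},\\
 X_0=\{\tfrac52mt<|x-c|<\tfrac32R,\ x_3<-t\}.
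\end{gather*}
We apply Lemma~\ref{lem:cross}. Chains of three-ball inequalities in the shells $\{0.9s<|x-c|<1.1s\}$ give the first inequality in \eqref{eq:three}, with an exponent $\alpha>0$ independent of $m,t,R$. The Carleman weights $|y-c|^{-\gamma}$ with small $\gamma>0$ give the second, with $\beta\geq1-C/\log m$. Fix $m$ so that $\alpha+\beta>1$. Then $K$ extends to $X'\times Y'$.

For fixed $x$, this extension is the continuation of $k_1(x,\cdot)$ along vertical segments from $V_-$. Thus different choices of $y^0$ give compatible extensions, and these equal $k_2$ when $x_3<1$. We obtain $K$ for $y_3\geq1$, $|x-y|>C_1y_3$, with $C_1=3m+3$. Exchanging the variables gives an extension for $x_3\geq1$, $|x-y|>C_1x_3$. The two agree if $|x-y|>(C_1+1)\max(x_3,y_3)$, as one sees by moving $x$ vertically into $V_-$.

Let $\ell_0$ be the hyperbolic distance on $\{x_3>0\}$, so that $\cosh\ell_0=1+|x-y|^2/(2x_3y_3)$. We have shown that, for an absolute constant $C_2$, the kernel $K$ is defined and locally uniformly bounded outside
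\[
 S=\{x=y\}\cup\{x_3\ge1,\ y_3\ge1,\ \ell_0\le C_2\}.
\]
Choose $t_0>0$ so that $\ell_0\geq3t_0$ when $x,y\in\overline B_5$, $x_3,y_3\ge1$ and $|x-y|\ge\theta$. Put
\[
 \ell(x,y)=\ell_0(x,y)-\eta\log\cosh\ell_0(y,p).
\]
The function $\log\cosh\ell_0(\cdot,p)$ is nonnegative and proper, with bounded hyperbolic gradient and Hessian. Hence $S\cap\{\ell\ge t_0\}$ is compact. By \eqref{eq:index}, $\ell$ is admissible on this set when $\eta>0$ is small. We also take $\eta$ so small that $\ell\geq2t_0$ on the pairs just mentioned. Lemma~\ref{lem:sweep}, with defining functions $1-x_3$, $1-y_3$ and $\ell_0-C_2$, gives the extension with uniform bounds.

By elliptic estimates, $H$ is precompact in $C^\infty_{\mathrm{loc}}$. Every limit is harmonic in $y$ on the connected set $B_3\setminus\overline B(x,\theta)$ and vanishes for $y_3<1$. It is therefore zero.
\end{proof}

\subsection{The transfer operator}
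For $g_1$-Beltrami fields $w,u$ near a sphere $\mathbb S\subset B_5$ of radius $r$, we have
\begin{equation}\label{eq:pairing}
 \Bigl|\lambda^{-1}\int_{\mathbb S}w\wedge u\Bigr|\le Cr^3\sup_{\mathbb S}|w|\,\sup_{\mathbb S}|u|,
\end{equation}
with $C$ independent of $\lambda$. Indeed, split the pullbacks to $\mathbb S$ into exact and coexact parts. The wedge product of the exact parts has integral zero. Since $dw=\lambda*w$, the coexact part of $w$ has $L^2(\mathbb S)$ norm at most $Cr|\lambda|\norm w_{L^2(\mathbb S)}$, and likewise for $u$.

For a $g_1$-Beltrami field $u$ on $B_5$, define
\begin{equation}\label{eq:T}
 Tu(y)=\lambda^{-1}\int_{\p B_4}K(\cdot,y)\wedge u
      =u(y)+\lambda^{-1}\int_{\p B_4}H(\cdot,y)\wedge u,\qquad y\in B_3 .
\end{equation}
The second equality is \eqref{eq:reproduce}. The fields $v_i=Tu_i$ are $g_2$-Beltrami, do not depend on $\theta$, and equal $u_i$ on $B_1$. By Lemma~\ref{lem:initial} and \eqref{eq:pairing}, $v_i-u_i\to0$ in $C^\infty_{\mathrm{loc}}(B_3)$.

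Define $\wt Z$ by $v_4=\sum\wt Z^av_a$, and put $\Xi=\wt Z^{-1}\circ Z$ near $\overline B_2$. This map converges smoothly to the identity and equals it on $B_1$. Replace $g_2$, the $v_i$, and the $y$ variable of $K$ by their pullbacks under $\Xi$. For $y\in B_2$, equations \eqref{eq:Heq} and \eqref{eq:T} and the conclusion of Lemma~\ref{lem:initial} remain valid. In addition, \eqref{eq:paired} now holds. It remains to prove that $g_2=g_1$ on $B_{3/2}$ for one small $\eps$.

\subsection{Shrinking the radius}
\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $n$ be the absolute constant of Lemma~\ref{lem:weighted}, and use the operator $A$ of Section~\ref{sec:rigid} with $N=8n+50$. For large $\tau_0$ and $j\geq0$, put
\[
 a_j=\tfrac23-\tfrac162^{-j},\qquad \tau_j=4^j\tau_0,\qquad
 \rho_j(y)=\exp\bigl(-\tau_j(|y|^{-1}-a_j)\bigr),\qquad
 \Omega_j=B_{1/a_{j+1}} .
\]
Thus $B_{3/2}\subset\Omega_j\subset B_2$. With $\Lambda_j=2^j\tau_0/12$ and $s=(|y|^{-1}-a_j)/(a_{j+1}-a_j)$, we have
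\begin{equation}\label{eq:profiles}
 \rho_j=e^{-\Lambda_js},\qquad \rho_{j+1}=e^{-4\Lambda_j(s-1)},\qquad
 \Omega_j=\{s>1\},\qquad \Omega_{j+1}=\{s>\tfrac32\}.
\end{equation}
In particular, $\rho_j^4\le\rho_{j+1}\le1$ on $\Omega_j$, and $\rho_{j+1}\le\rho_j$ on $\Omega_{j+1}$. For $\tau_0\ge144$ we have $\tau_j\le\Lambda_j^2$. Hence any fixed positive power of $\rho_j$ times any fixed power of $\tau_j$ is small on $\Omega_j$, uniformly in $j$, when $\tau_0$ is large.

We prove the following statement by induction.

\smallskip
\noindent$(\mathrm I_j)$\quad \emph{The kernel $K$ extends to the complement in $B_5\times\Omega_j$ of
\[
 S_j=\{x=y\}\cup\{|y|\ge1,\ |x-y|\le\rho_j(y)\},
\]
and $|H(x,y)|\le\rho_j(y)^{-4}$ when $y\in\Omega_j$, $|y|\geq1$ and $|x-y|=2\rho_j(y)$.}
\smallskip

The constants $C$ below are independent of $j$, $\tau_0$ and small $\eps$. We first fix $\tau_0$ large enough for the induction step. Then $(\mathrm I_0)$ holds for small $\eps$, by Lemma~\ref{lem:initial} with $\theta<e^{-\tau_0}$. Assume $(\mathrm I_j)$, and write $\rho=\rho_j(y)$, $\kappa=\rho_{j+1}(y)$ and $\tau=\tau_{j+1}$.

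\emph{Step 1: smallness of the metric difference and of $H$.} Let $y\in\Omega_j$ and $|y|\ge1$. By Stokes' theorem, the sphere in \eqref{eq:T} can be replaced by $\p B(y,2\rho)$. This defines $Tu(y)$ for every $g_1$-Beltrami field near $\overline B(y,2\rho)$, and \eqref{eq:pairing} gives $|Tu(y)-u(y)|\le C\rho^{-1}\sup|u|$. Subtract from $u$ the combination of the $u_i$, $\deg q_i\le N+1$, that has the same $N$-jet at $y$. The operator $T-\Id-A$ annihilates this combination. Taylor's formula gives
\begin{equation}\label{eq:taylor}
 |(Tu-u-Au)(y)|\le C\rho^N\norm u_{C^{N+1}(\overline B(y,2\rho))} .
\end{equation}
Since $\rho_j$ increases with $|y|$, we obtain $e(|y|)\le C\rho^N$. By Proposition~\ref{prop:rigid},
\begin{equation}\label{eq:small}
 \sum_m|A_m(y)|+\sum_{|\alpha|\le4}|\p^\alpha(g_2-g_1)(y)|\le C\rho^{N/2}\le\kappa^3 .
\end{equation}

Let $x\in B_4$ with $|x-y|>2\rho$. Apply the first identity in \eqref{eq:reproduce}, with pole $x$, to the field $K(\cdot,y)$ on $B_4\setminus\overline B(y,2\rho)$. The integral over $\p B_4$ is a $g_2$-Beltrami field in $y\in\Omega_j$. It vanishes on $B_1$ by the second identity in \eqref{eq:reproduce}, and hence vanishes everywhere. What remains is
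\[
 K(x,y)=T\bigl(k_1(\cdot,x)\bigr)(y).
\]
Now \eqref{eq:kbound}, \eqref{eq:taylor} and \eqref{eq:small} give
\begin{equation}\label{eq:outer}
 |H(x,y)|\le C\rho^{N/2}|x-y|^{-N-4}\le C\rho^{N/4-1}
 \qquad\text{if }\tfrac14\rho^{1/4}\le|x-y|\le1 .
\end{equation}

\emph{Step 2: extension of the kernel.} By \eqref{eq:small}, Lemma~\ref{lem:weighted} applies on
\[
 \cU=\{y\in\Omega_j,\ |y|>\tfrac12,\ 0<|x-y|<\tau^{-3}\}.
\]
Let $\ell$ be the distance function in that lemma. If $s\le21/20$, then \eqref{eq:profiles} gives $\rho^{1/4}/\kappa\le e^{-\Lambda_j/16}$. Therefore
\begin{equation}\label{eq:compact}
 \{(x,y)\in\cU:|y|\ge1,\ \ell\ge\tfrac12,\ |x-y|\le2\rho^{1/4}\}
\end{equation}
lies in $\{s>21/20\}$ and is compact in $\cU$. Apply Lemma~\ref{lem:sweep} to $S_j$ with $t_0=1/2$. Its defining functions are $1-|y|$ and $|x-y|-\rho_j(y)$. The first does not depend on $x$, and the second increases, as $\ell$ does, when $x$ moves in the direction $x-y$. So the hypotheses hold, and $K$ extends across $S_j\cap\{\ell>1/2\}$. This proves the first part of $(\mathrm I_{j+1})$.

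\emph{Step 3: the bound.} Let $\chi=\chi_0(|x-y|/\rho^{1/4})$, where $\chi_0$ is smooth, equals one on $[0,1]$, and vanishes on $[2,\infty)$. Put $F=\chi H$. The set $\supp F\cap\{\ell\ge1\}$ lies in \eqref{eq:compact}. There $|x-y|\ge\rho^4/2$, so the right-hand side of \eqref{eq:Heq} is $O(\rho^{N/2-20})$.

The function $\rho_j$ varies by a bounded factor on balls of radius $\rho^{1/4}$ centered in $\{s>21/20\}$, and these balls lie in $\Omega_j$. Thus \eqref{eq:outer} and interior estimates give $|\p H|\le C\rho^{N/4-5/4}$ on $\supp d\chi\cap\{\ell\geq1\}$. Consequently
\[
 |L_{1,x}F|+|L_{2,y}F|\le C\bigl(\rho^{N/4-2}+\rho^{N/2-20}\bigr)\le C\rho^{2n+2}
 \qquad\text{on }\{\ell\ge1\}.
\]
Since $\kappa\ge\rho^4$, the estimate \eqref{eq:weighted} yields
\[
 \int_{\cU\cap\{|x-y|\ge3\kappa/2\}}|\chi H|^2\,dx\,dy\le C .
\]
Let $y\in\Omega_{j+1}$, $|y|\ge1$ and $|x-y|=2\kappa$. The ball of radius $\kappa/10$ about $(x,y)$ in $\R^6$ lies in this region of integration, and $\chi=1$ on it. The interior estimate for $L_{1,x}+L_{2,y}$ gives $|H(x,y)|\le C\kappa^{-3}\le\kappa^{-4}$. This proves $(\mathrm I_{j+1})$.

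Thus \eqref{eq:small} holds for every $j$, with the same $\eps$. On $B_{3/2}$ we have $\rho_j\le e^{-\Lambda_j}\to0$, so $g_2=g_1$ there. Undoing the normalization and the dilation proves the theorem.
\end{proof}

\section{Global continuation}\label{sec:global}

\subsection{Continuation of the isometry}
\begin{prop}\label{prop:global}
Under the hypotheses of Theorem~\ref{thm:main} or Theorem~\ref{thm:analytic}, there is an orientation preserving isometry $\Phi:\cN_1\setminus F_1\to\cN_2\setminus F_2$ that is the identity on $O\setminus F_1$.
\end{prop}
\begin{proof}
Consider the connected open sets $U$ with $O\setminus F_1\subset U\subset\cN_1\setminus F_1$ that carry an orientation preserving local isometry $\Phi:U\to\cN_2$ satisfying
\begin{equation}\label{eq:matched}
 G_1J=\Phi^*(G_2J)\qquad(J\in\cD).
\end{equation}
The identity on $O\setminus F_1$ is an example. Equation \eqref{eq:matched} says that $x$ and $\Phi(x)$ are matched by $d\Phi_x$. By Proposition~\ref{prop:separation}, all these maps agree on overlaps, are injective, and avoid $F_2$. Hence there is a largest such $U$.

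Suppose that $U\ne\cN_1\setminus F_1$. Then there is a small geodesic ball $V_-\subset U$, with center $c$, whose boundary contains a point $p\in\cN_1\setminus(F_1\cup U)$. Along the radius from $c$ to $p$, the map $\Phi$ has a limit $p'\in\wt M_2$. Its differential converges along a subsequence to a linear isometry, which matches $p$ with $p'$.

The point $p'$ does not lie in $E$. Otherwise $\Phi(x)\in O$ for $x$ near $p$ on the radius, so $\Phi(x)=x$ by uniqueness of matches, and $p\in E\cap(\cN_1\setminus F_1)\subset U$. Proposition~\ref{prop:separation} now gives $p'\in\cN_2\setminus F_2$. Therefore the formula
\[
 \wt\Phi=\exp_{\Phi(c)}\circ\,d\Phi_c\circ\exp_c^{-1}
\]
extends $\Phi|_{V_-}$ smoothly to a neighborhood of $p$. Its differential at $p$ is an isometry, so it is a diffeomorphism near $p$. We work in neighborhoods of $p$ and $p'$ that avoid $\overline{O_0}$ and the sets $F_j$.

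In the analytic case, $\wt\Phi^*g_2=g_1$ near $p$ by analytic continuation, and we put $\Phi'=\wt\Phi$. In the smooth case, $\cD=\Omega_c^1(O_0)$. Equation \eqref{eq:matched} then shows that $G_1$ and $(\Phi\times\Phi)^*G_2$ agree on $U\times O_0$. For fixed $x\in U$, both are Beltrami fields in $y\in U\setminus\{x\}$, so they agree off the diagonal of $U\times U$. Apply Theorem~\ref{thm:local} to $g_1$ and $\wt\Phi^*g_2$, and put $\Phi'=\wt\Phi\circ\Xi$.

In both cases, $\Phi'$ is an orientation preserving isometry on a connected neighborhood $V$ of $p$, and it equals $\Phi$ on a nonempty open set. By unique continuation it satisfies \eqref{eq:matched} on $V$. It therefore agrees with $\Phi$ on all of $U\cap V$, contrary to maximality.

Thus $U=\cN_1\setminus F_1$. The argument used only Proposition~\ref{prop:green}, whose conclusion is symmetric in the two manifolds. It also gives a map in the opposite direction, and uniqueness of matches shows that the two maps are inverse.
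\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:analytic}]
Extend the map of Proposition~\ref{prop:global} by the identity on $Q$. Removing the boundary and a finite set does not change the length distance of $\wt M_j$. Hence $\Phi$ extends to a distance preserving homeomorphism $\wt M_1\to\wt M_2$. By the Myers--Steenrod theorem it is smooth in the interior, and so is its restriction to the boundary. It commutes with the normal exponential maps, so it is smooth up to the boundary. Since it is the identity on $\overline E$, it restricts to an isometry $M_1\to M_2$ that fixes $D$.

Let $f\in\mathcal F$. The Beltrami fields $u_f^1$ and $\Phi^*u_f^2$ have the same tangential trace on $D$, and so they coincide. Their normal components give $f=f\circ\Phi$, where $f$ is extended by zero on both boundaries. If $\Phi$ moved a point of $\Gamma$, it would move some nonempty open set $\Gamma'\subset\Gamma$ off itself. But $\mathcal F$ contains a nonzero function supported in $\Gamma'$. This contradiction proves \eqref{eq:conclusion}.
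\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:NT}]
If $b_1(M_1)=0$, then $\cC_1^\Gamma$ is the graph of $\Sigma_1^\Gamma=\Sigma_2^\Gamma$. It is therefore contained in $\cC_2^\Gamma$, and Theorem~\ref{thm:main} applies.
\end{proof}

\appendix
\section{Continuation of mixed kernels}\label{app:extension}

The results of this appendix are versions for Beltrami fields of continuation results in \cite[Section~3]{OAa} and \cite[Appendix~A]{CFKU}. The first uses the classical method of doubly orthogonal bases; see \cite{Zer}.

\begin{lem}[Extension from a cross]\label{lem:cross}
Let $X_0\Subset X$, $X'\subset X$ and $Y_0,Y'\subset Y$ be bounded open sets. Suppose that all $g_1$-Beltrami fields $u$ on $X$ and all $g_2$-Beltrami fields $v$ on $Y$ satisfy
\begin{equation}\label{eq:three}
 \sup_{X'}|u|\le C\norm u_{L^2(X_0)}^\alpha\norm u_{L^2(X)}^{1-\alpha},\qquad
 \sup_{Y'}|v|\le C\norm v_{L^2(Y_0)}^\beta\norm v_{L^2(Y)}^{1-\beta},
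\end{equation}
where $\alpha,\beta\in(0,1)$ and $\alpha+\beta>1$. Let $K$ be a bounded mixed kernel on $(X_0\times Y)\cup(X\times Y_0)$. Then there is a mixed kernel on $X'\times Y'$ that equals $K$ on $X'\times(Y_0\cap Y')$ and is bounded by $C'\sup|K|$. The constant is uniform for bounded frequencies and for metrics in a compact subset of $C^\infty$.
\end{lem}
\begin{proof}
Restriction to $X_0$ is a compact operator on the space of $L^2$ Beltrami fields on $X$. By interior estimates, its nonzero singular values satisfy $\sigma_k\le C_mk^{-m}$ for every $m$. Let $e_k$ be corresponding orthonormal singular vectors, and put
\[
 w_k(y)=\sigma_k^{-2}\pair{K(\cdot,y)}{e_k}_{L^2(X_0)},\qquad y\in Y .
\]
These are $g_2$-Beltrami fields. Normalize $\sup|K|=1$. Then $\norm{w_k}_{L^2(Y)}\le C\sigma_k^{-1}$. For $y\in Y_0$ we have $w_k(y)=\pair{K(\cdot,y)}{e_k}_{L^2(X)}$, so $\norm{w_k}_{L^2(Y_0)}\le C$. By \eqref{eq:three}, the terms of $\sum_ke_k(x)\otimes w_k(y)$ are bounded on $X'\times Y'$ by $C\sigma_k^{\alpha+\beta-1}$. The sum is therefore a mixed kernel. It equals $K$ for $y\in Y_0\cap Y'$, since fields that vanish on $X_0$ also vanish on $X'$.
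\end{proof}

\begin{definition}
A smooth function $\ell(x,y)$ is \emph{admissible} at a point if $d_x\ell\ne0$ and $d_y\ell\ne0$ there and, for some $b>0$ and some metrics conformal to $g_1$ and $g_2$, its product Hessian satisfies
\[
 \Hess\ell\bigl((v,w),(v,w)\bigr)\ge8b\bigl(|v^\perp|^2+|w^\perp|^2\bigr)-b\bigl(|v|^2+|w|^2\bigr).
\]
Here $\perp$ denotes orthogonal projection onto $\ker d_x\ell$ or $\ker d_y\ell$.
\end{definition}

The basic example is the length $\ell$ of a geodesic joining $x$ to $y$ along which the sectional curvature is at most $-k^2<0$. Its Hessian is the index form of the normal Jacobi field $J$ with end values $v^\perp,w^\perp$. Hence
\begin{equation}\label{eq:index}
 \Hess\ell\bigl((v,w),(v,w)\bigr)\ge\int_0^\ell\bigl(|J'|^2+k^2|J|^2\bigr)
 \ge\tfrac12k\tanh(k\ell)\bigl(|v^\perp|^2+|w^\perp|^2\bigr).
\end{equation}

\begin{lem}\label{lem:point}
If $\ell$ is admissible at $z_0$, then a mixed kernel defined near $z_0$ on $\{\ell>\ell(z_0)\}$ extends to a neighborhood of $z_0$. The extension is bounded in terms of the kernel on a compact subset of $\{\ell>\ell(z_0)\}$. The neighborhood, the compact set and the bound are uniform for bounded frequencies and small smooth perturbations of the metrics.
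\end{lem}
\begin{proof}
Use normal coordinates for the two conformal metrics, with $z_0=(0,0)$ and $\ell(z_0)=0$. Put
\[
 \phi_1(x)=d_x\ell(z_0)x+4b|x^\perp|^2-b|x|^2,\qquad \phi=\phi_1-\tfrac b2|x|^2,
\]
and define $\psi_1(y),\psi(y)$ in the same way. For small $r$ we have $\ell\ge\phi_1+\psi_1$ on $\{|x|,|y|\le r\}$. At the origin, the trace of $\Hess\phi$ on every plane containing $\nabla\phi$ is $2b>0$. This is H\"ormander's strict pseudoconvexity condition. It persists on $B_r$ for the weight $f(\phi)$, where $f(t)=t-\gamma t^2$, if $r$ and $\gamma>0$ are small. Thus \cite[Chapter~VIII]{Hor}, for large $\tau$,
\[
 \tau^3\norm{e^{\tau f(\phi)}w}^2+\tau\norm{e^{\tau f(\phi)}\p w}^2\le C\norm{e^{\tau f(\phi)}L_1w}^2,
 \qquad w\in C_c^\infty(B_r).
\]
For $0<s\ll br^2$, set
\[
 X=B_r\cap\{\phi_1>-s\},\qquad X_0=B_{3r/4}\cap\{\phi_1>s+s^3\},\qquad X'=B_{r/3}\cap\{\phi>-s^3\}.
\]
Take a cutoff $\chi$ that equals one on $B_{r/2}\cap\{-s+2s^3\le\phi_1\le s+2s^3\}$ and is supported in $B_{2r/3}\cap\{-s+s^3<\phi_1<s+3s^3\}$. A point of $\supp d\chi$ either satisfies $\phi\le-s+2s^3$, or lies in a fixed compact subset of $X_0$ and satisfies $\phi\le s+3s^3$. Apply the Carleman estimate to $\chi u$, where $u$ is a Beltrami field on $X$. Together with interior estimates, it gives
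\[
 \sup_{X'}|u|\le Ce^{\tau(s-\gamma s^2+O(s^3))}\norm u_{L^2(X_0)}
 +Ce^{-\tau(s+\gamma s^2+O(s^3))}\norm u_{L^2(X)} .
\]
Optimizing in $\tau$ gives the first inequality in \eqref{eq:three}, with $\alpha=\frac12+\frac12\gamma s+O(s^2)>\frac12$. The same construction in $y$ gives sets $Y,Y_0,Y'$ and an exponent $\beta>\frac12$.

On the cross we have $\ell\ge s^3$, so Lemma~\ref{lem:cross} gives a mixed kernel on $X'\times Y'$. The connected set $\{|x|,|y|<r/3,\ \phi>0,\ \psi>0\}$ lies in both domains, meets $X'\times Y_0$, and has $z_0$ in its closure. By unique continuation the two kernels agree on it, and hence on $\{\ell>0\}$ near $z_0$.
\end{proof}

\begin{lem}\label{lem:sweep}
Let $S$ be relatively closed in an open set $\cU\subset\R^6$, let $K$ be a mixed kernel on $\cU\setminus S$, and let $\ell\in C^\infty(\cU)$. Suppose that $S'=S\cap\{\ell\ge t_0\}$ is compact and that $\ell$ is admissible on $S'$. Suppose also that, near each point of $S'$, the set $S$ is given by finitely many smooth inequalities $f_i\le0$, where no $df_i$ is a nonpositive multiple of $d\ell$. Then $K$ extends across $S\cap\{\ell>t_0\}$.

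If $K^\eps$ is a locally uniformly bounded family of mixed kernels, for bounded frequencies and metrics converging smoothly to $g_1,g_2$, then for each $t>t_0$ the kernels with small $\eps$ extend across $S\cap\{\ell>t\}$, with locally uniform bounds.
\end{lem}
\begin{proof}
Since $\ell$ has no critical point on $S'$, every component of $(\cU\setminus S)\cup\{\ell>t\}$ meets $\cU\setminus S$ when $t\geq t_0$. So extensions are unique. Let $t_*$ be the infimum of the $t\ge t_0$ for which $K$ extends to this set, and suppose that $t_*>t_0$.

Lemma~\ref{lem:point} gives an extension to a small ball about each point of $S\cap\{\ell=t_*\}$. For each $f_i$ vanishing at the center, the part of the ball where $f_i>0$ is connected and meets $\{\ell>t_*\}$. Hence the extension agrees with $K$ wherever $K$ is already defined. Shrink all the radii by a factor of three. If two of the smaller balls meet, then one lies in the original ball of the other, and their extensions agree by unique continuation. By compactness, finitely many of these balls extend $K$ past the level $t_*$, a contradiction.

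For a family, define $t_*$ using the second assertion. The same argument applies, since it uses finitely many compact subsets of $\{\ell>t_*\}$ and the bounds in Lemma~\ref{lem:point} are uniform.
\end{proof}

\section{A weighted estimate near the diagonal}\label{app:weighted}

The proof below uses the two integrations by parts of \cite{CFKU}. Its important feature is that no information is required on the inner boundary $\ell=1$.

\begin{lem}\label{lem:weighted}
There are constants $n\in\mathbb N$ and $C$ with the following property. Let $g_1,g_2$ be sufficiently close to the Euclidean metric in $C^\infty$, let $|\lambda|\le1$, and let $\tau$ be sufficiently large. Put $\kappa(y)=\exp(-\tau(|y|^{-1}-a))$, with $a\in\R$. Let $V\subset\{\frac12<|y|<2\}$ be an open set on which
\begin{equation}\label{eq:close}
 \kappa\le1,\qquad |\p^\alpha(g_2-g_1)|\le\kappa^3\quad(|\alpha|\le4).
\end{equation}
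On $\cU=\{y\in V,\ 0<|x-y|<\tau^{-3}\}$, let $\ell(x,y)$ be the distance of $\kappa^{-2}g_1$.
\begin{enumerate}
\item The function $\ell$ is smooth, $\frac9{10}\le\kappa(y)\ell/|x-y|\le\frac{11}{10}$, and $d_x\ell(x-y)>0$. It is admissible where $\ell\ge\frac12$.
\item If $F$ is a smooth double form on $\cU\cap\{\ell>\frac12\}$ and $\supp F\cap\{\ell\ge1\}$ is compact in $\cU$, then
\begin{equation}\label{eq:weighted}
 \int_{|x-y|\ge3\kappa(y)/2}|F|^2\,dx\,dy
 \le C\int_{\ell\ge1}\kappa(y)^{-n-1}\bigl(|L_{1,x}F|^2+|L_{2,y}F|^2\bigr)\,dx\,dy .
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Put $\wh g_j=\kappa^{-2}g_j$ and $\eta=\tau\kappa$. On $\cU$ the ratio $\kappa(x)/\kappa(y)$ is close to one. Unless stated otherwise, gradients, norms and integrals on the product refer to $\wh g_1\oplus\wh g_1$. We write $\triangle=\divg\operatorname{grad}$, with $\triangle_x$ taken in $\wh g_1$ and $\triangle_y$ in $\wh g_2$. Errors $o(1)$ are uniform as $\tau\to\infty$.

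\emph{Geometry.} In the coordinates $\tau(x-y^0)$, the metric $\eta(y^0)^2\wh g_1$ is uniformly positive and uniformly bounded in $C^\infty$ on the unit ball. Our pairs have separation at most $\tau^{-2}$ in these coordinates. This proves the first sentence of (1). It also gives
\[
 \kappa\ell\le2\tau^{-3},\qquad |\nabla^i\ell|\le C_i\ell^{1-i}.
\]
The function $D(x,y)=\ell\triangle_x\ell=\frac12\triangle_x\ell^2-1$ is smooth across the diagonal and equals $2+O(\eta^2\ell^2)$. The difference $D(x,y)-D(y,x)$ is antisymmetric, so it vanishes to third order. Hence $\beta_0=(D(x,y)-D(y,x))/(2\ell)$ satisfies
\begin{equation}\label{eq:beta}
 |\nabla^i\beta_0|\le C\eta^3\ell^{2-i},\qquad i=0,1,2 .
\end{equation}

Let $\psi=|y|^{-1}$. The sectional curvature of $\wh g_1$ on a plane $\Pi$ is
\[
 \kappa^2\bigl(\operatorname{sec}_{g_1}(\Pi)-\tau\tr_\Pi\Hess_{g_1}\psi-\tau^2|\nabla\psi|_{\Pi^\perp}^2\bigr),
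\]
where the last norm is that of the $g_1$-gradient projected onto $\Pi^\perp$. For the Euclidean metric, $\tr_\Pi\Hess\psi+9|\nabla\psi|_{\Pi^\perp}^2\ge|y|^{-3}$ when $|y|\le3$. So the curvature is at most $-c\tau\kappa^2$. By \eqref{eq:index},
\begin{equation}\label{eq:convex}
 \Hess\ell\bigl((v,w),(v,w)\bigr)\ge c\tau\kappa^2\ell\bigl(|v^\perp|^2+|w^\perp|^2\bigr).
\end{equation}
Where $\ell\ge\frac12$ we have $\eta\le1$. There \eqref{eq:close} shows that $\wh g_2-\wh g_1$ and its first four covariant derivatives are $O(\kappa^3)$. Using $\wh g_2$ in the second factor changes \eqref{eq:convex} by $O(\kappa^3)(|v|^2+|w|^2)$. This proves admissibility.

\emph{Transverse derivatives.} Let $W=(\ell-1)_+^n$ with $n\ge3$, and let $W'$ be its derivative in $\ell$. Note that $nW\le\ell W'$. For a real function $f$ with the support property in (2), put
\begin{gather*}
 I_1=\int\tau\kappa^2\ell W|\nabla f|^2,\qquad I_2=\int\tau\kappa^2W'f^2,\qquad
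 R=\int\ell W\bigl(|\triangle_xf|^2+|\triangle_yf|^2\bigr).
\end{gather*}
Define $I_1^\perp$ like $I_1$, with $|\nabla_x^\perp f|^2+|\nabla_y^\perp f|^2$ in place of $|\nabla f|^2$. Set
\[
 \mathcal G=\wh g_1^{-1}\oplus\bigl(-|d_y\ell|_{\wh g_2}^{-2}\,\wh g_2^{-1}\bigr),\qquad
 \mathcal Pf=\divg(\mathcal G\,df),\qquad X=\mathcal G\,d\ell,\qquad \beta=\tfrac12\divg X .
\]
Then $X\ell=0$. Integration by parts gives
\begin{equation}\label{eq:identity}
 -\int W(Xf+\beta f)\mathcal Pf
 =\int W'(Xf)^2-\frac12\int W(\mathcal L_X\mathcal G)(df,df)-\frac12\int\mathcal P(W\beta)f^2,
\end{equation}
where $\mathcal L_X$ is the Lie derivative and
\[
 \mathcal P(W\beta)=W\mathcal P\beta+2W'(X\beta+\beta^2).
\]
If $g_2=g_1$, then $\beta=\beta_0$, and $-\frac12(\mathcal L_X\mathcal G)(df,df)$ is the value of $\Hess\ell$ on the vector $(\nabla_xf,-\nabla_yf)$. In general, $\mathcal G$ and $X$ differ from their values in that case by $O(\kappa^3)$, together with three derivatives. Thus $\beta$ satisfies \eqref{eq:beta} on $\{\ell\geq1\}$, and
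\[
 |\mathcal P(W\beta)|+\ell^{-1}W\beta^2\le C\eta^3\ell W'=o(1)\tau\kappa^2W' .
\]
Also $|\mathcal Pf|\le C(|\triangle_xf|+|\triangle_yf|+\kappa^3|\nabla f|)$. Insert these bounds and \eqref{eq:convex} into \eqref{eq:identity}. The Cauchy--Schwarz inequality lets us absorb the term containing $Xf$, and gives
\begin{equation}\label{eq:transverse}
 I_1^\perp\le CR+o(1)(I_1+I_2).
\end{equation}

\emph{Radial derivatives.} Let $\wt W=\int_1^\ell t(t-1)_+^n\,dt$, so that $\wt W\le\ell^2W/n$, and write $\p_\ell=\nabla_x\ell\cdot\nabla_x$. For fixed $y$,
\begin{align*}
 \int\wt W(\p_\ell f)\triangle_xf
 ={}&\frac12\int\ell W\bigl(|\nabla_x^\perp f|^2-|\p_\ell f|^2\bigr)\\
 &+\int\wt W\Bigl(\tfrac12(\triangle_x\ell)|\nabla_xf|^2-\Hess_x\ell(\nabla_xf,\nabla_xf)\Bigr).
\end{align*}
The last integral is at most $(C/n)\int\ell W|\nabla_xf|^2$ in absolute value, with $C$ independent of $n$. We now fix $n$ so large that it can be absorbed. This gives
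\[
 \int\ell W|\nabla_xf|^2\le C\int\ell W|\nabla_x^\perp f|^2+C\int\ell^3W|\triangle_xf|^2 .
\]
The same calculation applies in $y$ with the metric $\wh g_2$, for which $|d_y\ell|=1+O(\kappa^3)$. Multiply by $\tau\kappa^2$, evaluated at the fixed variable, and integrate. Since $\tau\kappa^2\ell^2\le1$, we get $I_1\le CI_1^\perp+CR$.

\emph{The function itself.} In polar coordinates about $y$ the volume density increases with $\ell$, because the curvature is negative. Hence $\int W'f^2\le2\int W|f\p_\ell f|$. As $W^2\le\ell WW'$, this gives $I_2\le CI_1$. Combining the last two estimates with \eqref{eq:transverse}, we obtain
\begin{equation}\label{eq:scalar}
 I_1+I_2\le CR .
\end{equation}

\emph{The system.} Apply \eqref{eq:scalar} to the nine components of $f=\kappa(x)^{1/2}\kappa(y)^{1/2}F$ and add. In coordinates, $L_j$ equals $-\triangle_{g_j}$ plus a first order system with bounded coefficients. The conformal change formula in dimension three is
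\[
 \triangle_{\kappa^{-2}g}(\kappa^{1/2}w)=\kappa^{5/2}\triangle_gw-\kappa^3(\triangle_g\kappa^{-1/2})w ;
\]
see, for instance, \cite[Proposition~2.1]{CLLT}. It gives
\[
 |\triangle_xf|+|\triangle_yf|\le C\kappa^3\bigl(|L_{1,x}F|+|L_{2,y}F|\bigr)+C\kappa|\nabla f|+C\eta^2|f| .
\]
The last two terms contribute at most $C\tau^{-1}I_1+C\tau^{-3}I_2$ to $R$, and are absorbed. Finally, the product volume is comparable to $\kappa^{-6}dx\,dy$, we have $\ell W\le\kappa^{-n-1}$, and $W'\ge c$ where $|x-y|\ge3\kappa/2$. The bound for $I_2$ therefore implies \eqref{eq:weighted}.
\end{proof}

\end{document}
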